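\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{A note on the interior of dilated and rotated sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
For $0<s<d$, I construct an Ahlfors $s$-regular compact set $A\subset\R^{d}$ such that $A+SA$ is nowhere dense for every similarity $S$. I also show that all the sums $A+SB$ can be nowhere dense when $A$ has positive Lebesgue measure and $B$ has positive Hausdorff measure in any prescribed gauge which does not force positive Lebesgue measure. The case $d=1$ settles, in the negative, the Peres--Schlag interior problem for products of two sets.
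\end{abstract}

\maketitle

\section{Introduction}

In this note a \emph{similarity} is a linear map $S=tO$ of $\R^{d}$, where $O\in O(d)$ and $t>0$ is the \emph{ratio} of $S$. The group of similarities is denoted $\Sim(d)$. A \emph{gauge} is a non-decreasing function $h\colon(0,\infty)\to(0,\infty)$ with $h(0+)=0$, and $\mathcal{H}^{h}$ is the associated Hausdorff measure. Lebesgue measure is denoted $\mathcal{L}^{d}$, and $U(x,r)$ is an open ball.

Let $A,B\subset\R$ be compact. If both sets have positive length, then $A+tB$ contains an interval for all $t\neq0$, by the theorem of Steinhaus \cite{St}. If only $\Hd A+\Hd B>1$, then Marstrand's projection theorem \cite{Mar}, applied to $A\times B$, shows that $A+tB$ has positive length for almost every $t$. Is there a condition on the dimensions which guarantees that $A+tB$ contains an interval for almost every $t$, or at least for one $t$?

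Peres and Schlag \cite{PS} proved that almost every projection of a Borel set $E\subset\R^{n}$ to an $m$-plane has interior points if $\Hd E>2m$. Consequently, a typical sum $A+t_{2}A+\dots+t_{n}A$ contains an interval if $\Hd A>2/n$. For two summands this hypothesis is never satisfied. The standard planar set whose projections all have empty interior is the complement of countably many translates of a Besicovitch set, see \cite{Mat}. It is not a product, so it says nothing about sums. The interior problem for product sets was recently studied by Hong, Liang and Shen \cite{HLS}, who found a counterexample for two summands in $\mathbb{F}_{p}$. To my knowledge, the case of two summands in $\R$ has remained open.

It turns out that no size condition weaker than that of Steinhaus suffices. The same is true in $\R^{d}$, even if one may rotate $B$ as well as dilate it:

\begin{thm}\label{thm:main}
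Let $d\geq1$ and $\epsilon\in(0,1)$, and let $h$ be a gauge with $h(r)/r^{d}\to\infty$ as $r\to0$. Then there are compact sets $B\subset A\subset[0,1]^{d}$ with
\[
\mathcal{L}^{d}(A)\geq1-\epsilon\qquad\text{and}\qquad\mathcal{H}^{h}(B)>0
\]
such that $A+SB$ is nowhere dense for every $S\in\Sim(d)$.
\end{thm}

The hypothesis on $h$ is necessary. If $\liminf_{r\to0}h(r)/r^{d}<\infty$, then covering by equal cubes shows that every compact set with $\mathcal{H}^{h}(B)>0$ has $\mathcal{L}^{d}(B)>0$, and the theorem of Steinhaus applies. Taking $d=1$ and $h(r)=r\log(1/r)$ for small $r$ in Theorem \ref{thm:main}, one obtains a compact set $B\subset\R$ with $\Hd B=1$ such that $B+tB$ is nowhere dense for every $t\in\R$.

The set $B$ is built using very sparse scales, so one might hope for a positive result for sets which have the same size at all scales. A compact set $A$ is \emph{Ahlfors $s$-regular} if it is the support of a measure $\mu$ with $\mu(U(x,r))\sim r^{s}$ for all $x\in A$ and $0<r\leq1$. This assumption does not help either:

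\begin{thm}\label{thm:regular}
Let $d\geq1$ and $0<s<d$. Then there is an Ahlfors $s$-regular compact set $A\subset[0,1]^{d}$ such that $A+SA$ is nowhere dense for every $S\in\Sim(d)$.
\end{thm}

Equivalently, every similar copy of $A$ can be made disjoint from $A$ by an arbitrarily small translation. Theorem \ref{thm:regular} has the following consequence for orthogonal projections.

\begin{cor}\label{cor}
Let $1\leq m<n$ be integers and $m\leq s<m+1$. Then there is an Ahlfors $s$-regular compact set $E\subset\R^{n}$, which is a product of subsets of $\R$, whose projection to every $m$-plane is nowhere dense in that plane.
\end{cor}

Both theorems rest on one observation: if $y+Sz=a+Sb$, then $|y-a|=t|z-b|$. The rotation has disappeared, and on a logarithmic scale the dilation is a translation. One can therefore keep $a+Sb$ out of $A+SB$ by placing $A$ and $B$ on suitable concentric shells around $a$ and $b$. One pair of centres deals with a periodic set of values of $\log t$, and finitely many pairs deal with all values. Section \ref{s2} contains the resulting single-scale statement (Proposition \ref{mainProp}), which is iterated in Section \ref{s3}. Theorem \ref{thm:regular} and Corollary \ref{cor} are proved in Section \ref{s4}.

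\subsection{Related work and open problems}
The closest earlier result is the example of Hong, Liang and Shen \cite{HLS}. For primes $p\equiv3\pmod 4$, they give a set $A\subset\mathbb{F}_{p}$ with $(p-3)/4$ elements such that $A+tA\neq\mathbb{F}_{p}$ for all $t\neq0$. The omitted point depends on the quadratic character of $t$, and the use of two pairs of centres in Section \ref{s4} is a Euclidean analogue of this device. The scheme of assigning a separate obstruction to each member of a finite cover of the parameter space, and then iterating over rapidly decreasing scales, appears in Orponen's example \cite{O} on the $L^{p}$ norms of projections. For the role of the threshold $m+1$ in the general Peres--Schlag problem, see \cite{PK}.

Several large but nowhere dense sums are known for one fixed map $S$. Sannami \cite{Sa} found a smooth dynamically defined Cantor set $K$ such that $K-K$ has positive length and empty interior. Simon and Taylor \cite{ST} found a planar compact set $K$ of positive area such that $K+S^{1}$ has empty interior. See also \cite{BEKNP}. Positive results use more than dimension: for example Newhouse thickness \cite{PT}, or genericity among dynamically defined sets, as in the theorem of Moreira and Yoccoz \cite{MY}. Jung and Lai \cite{JL} survey the question of which pairs of Cantor sets have sums with interior for an interval of dilations.

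The proof of Theorem \ref{thm:main} also gives a Lebesgue null set containing a translate of every similar copy of a $d$-dimensional compact set, see Remark \ref{rem:packing}. For circles such a null set is due to Besicovitch and Rado \cite{BR} and Kinney \cite{Ki}. A related construction of M\'ath\'e, with prescribed centres in place of prescribed ratios, works for certain Cantor sets in $\R$ of dimension less than one \cite[Theorem 3.2]{Ke}.

I leave two questions open. Can one have $\mathcal{L}^{d}(A)>0$ in Theorem \ref{thm:main} with $B$ Ahlfors regular of dimension close to $d$? For $d\geq2$, does the theorem remain true with $\mathrm{GL}(d,\R)$ in place of $\Sim(d)$?

\section{A single-scale counterpart of Theorem \ref{thm:main}}\label{s2}

For $u\in\R$, write $\|u\|$ for the distance from $u$ to $\Z$.

\begin{definition}[Shell sets]
For $c\in\R^{d}$, $N>0$, $\phi\in\R$ and $\eta\in(0,\tfrac12)$, let
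\[
T(c,N,\phi,\eta):=\big\{z\in\R^{d}\setminus\{c\}:\big\|N\log|z-c|-\phi\big\|\leq\eta\big\}.
\]
This is a union of spherical shells centred at $c$, with radii in geometric progression.
\end{definition}

\begin{lemma}\label{lem:shells}
Let $a,b\in\R^{d}$, and let $S\in\Sim(d)$ have ratio $t$. Assume that $z\in T(b,N,\phi,\eta)$ and $y+Sz=a+Sb$. Then $y\neq a$, and
\[
\big\|N\log|y-a|\big\|\leq\|N\log t+\phi\|+\eta.
\]
\end{lemma}

\begin{proof}
Since $y-a=S(b-z)$, we have $|y-a|=t|z-b|>0$. Hence
\[
N\log|y-a|=(N\log t+\phi)+(N\log|z-b|-\phi),
\]
and the triangle inequality for $\|\cdot\|$ finishes the proof.
\end{proof}

The next proposition produces one gap near a prescribed point $x_{0}$, for all similarities at once.

\begin{proposition}\label{mainProp}
Let $\lambda,\mu$ be Borel probability measures on $\R^{d}$, where $\mu$ has no atoms, and let $\mathcal{Q}$ be a finite family of Borel sets. Let $x_{0}\in\R^{d}$ and $\rho>0$, and let $M\geq10$ be an integer. Then there are a compact set $F$ and an open set $G$, disjoint from each other, with the following properties.
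\begin{itemize}
\item[(i)] $\lambda(G)\leq10/M$.
\item[(ii)] $\mu(F\cap Q)\geq M^{-M-1}\mu(Q)$ for all $Q\in\mathcal{Q}$.
\item[(iii)] For every $S\in\Sim(d)$, with ratio $t$, there is $x\in U(x_{0},(1+t)\rho)$ such that $x-SF\subset G$.
\end{itemize}
\end{proposition}

\begin{remark}
The constant in (ii) is tiny, but it depends only on $M$. In particular, the cubes to which we will apply (ii) may be taken as small as we like after this constant is known.
\end{remark}

\begin{proof}[Proof of Proposition \ref{mainProp}]
We may assume that $\mu(Q)>0$ for all $Q\in\mathcal{Q}$. For a number $N>0$ and centres
\[
a\in U(x_{0},\rho)\qquad\text{and}\qquad b_{1},\dots,b_{M}\in U(0,\rho),
\]
all to be chosen later, define
\begin{align*}
F'&:=T(a,N,\tfrac12,\tfrac1M)\cap\bigcap_{j=1}^{M}T(b_{j},N,\tfrac jM,\tfrac1M),\\
G&:=\big\{y\in\R^{d}\setminus\{a\}:\big\|N\log|y-a|\big\|<\tfrac2M\big\}.
\end{align*}
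The set $F$ will be a compact subset of $F'$. The set $G$ is open, and it is disjoint from $F'$ because $\tfrac12-\tfrac1M\geq\tfrac2M$.

\subsection{The gap}
Property (iii) holds for any choice of $N$ and the centres. Indeed, let $S$ have ratio $t$, and pick $j\in\{1,\dots,M\}$ with $\|N\log t+j/M\|\leq1/(2M)$. Put $x:=a+Sb_{j}$, so that $|x-x_{0}|<(1+t)\rho$. If $z\in F'$ and $y=x-Sz$, then Lemma \ref{lem:shells} gives $y\neq a$ and
\[
\big\|N\log|y-a|\big\|\leq\frac1{2M}+\frac1M<\frac2M.
\]
Thus $x-SF'\subset G$. Note that the same set $G$ serves all the indices $j$.

\subsection{Choosing the centres}
We choose $a,b_{1},\dots,b_{M}$ independently and uniformly at random from their respective balls, and let $N$ be large.

\begin{claim}\label{c1}
Let $c$ be uniformly distributed in a ball $V\subset\R^{d}$, and let $z,z'\in\R^{d}$ be distinct. As $N\to\infty$, the law of $(N\log|z-c|,N\log|z'-c|)$ modulo $\Z^{2}$ converges weakly to the uniform measure on $\R^{2}/\Z^{2}$.
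\end{claim}

\begin{proof}
By Weyl's criterion, it suffices to show that $\mathbb{E}\,e^{2\pi iNu(c)}\to0$, where
\[
u(c):=k\log|z-c|+k'\log|z'-c|,\qquad(k,k')\in\Z^{2}\setminus\{0\}.
\]
The components of
\[
\nabla u(c)=k\,\frac{c-z}{|c-z|^{2}}+k'\,\frac{c-z'}{|c-z'|^{2}}
\]
are rational functions of $c$. They do not all vanish identically, since $\nabla u$ is unbounded near $z$ or near $z'$. Therefore $\nabla u\neq0$ Lebesgue almost everywhere. On the open set where $\nabla u\neq0$, preimages of null sets under $u$ are null. So the random variable $u(c)$ has a density, and the Riemann--Lebesgue lemma applies.
\end{proof}

Write $p:=(2/M)^{M+1}$. By Claim \ref{c1} and the independence of the centres, for all $z\neq z'$ we have
\[
\mathbb{P}(z\in F')\to p\qquad\text{and}\qquad\mathbb{P}(z,z'\in F')\to p^{2},\qquad N\to\infty.
\]
Since $\mu$ has no atoms, the diagonal is $(\mu\times\mu)$-null. Fubini's theorem and dominated convergence now give
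\[
\mathbb{E}\,\mu(F'\cap Q)\to p\mu(Q)\qquad\text{and}\qquad\mathbb{E}\big[\mu(F'\cap Q)^{2}\big]\to p^{2}\mu(Q)^{2},\qquad Q\in\mathcal{Q}.
\]
Hence $\mu(F'\cap Q)\to p\mu(Q)$ in probability. As $\mathcal{Q}$ is finite, for large $N$ the event
\begin{equation}\label{form1}
\mu(F'\cap Q)\geq\tfrac12p\mu(Q)\qquad\text{for all }Q\in\mathcal{Q}
\end{equation}
has probability at least $3/4$.

Similarly, Claim \ref{c1} shows that $\mathbb{P}(y\in G)\to4/M$ for every $y\in\R^{d}$. So $\mathbb{E}\,\lambda(G)\leq5/M$ for large $N$, and by Markov's inequality (i) holds with probability at least $1/2$.

Fix $N$ and centres for which both (i) and \eqref{form1} hold. Since $p/2>M^{-M-1}$, the inner regularity of $\mu$ gives a compact set $F\subset F'$ satisfying (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s3}

We prove a more general statement, in which $B$ is found inside a prescribed set. For $\delta\in2^{-\N}$, let $\mathcal{D}_{\delta}$ be the family of half-open dyadic cubes of side $\delta$ in $\R^{d}$.

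\begin{thm}\label{thm:general}
Let $\lambda,\mu$ be Borel probability measures on $\R^{d}$, with $\spt\mu$ compact. Let $h$ be a gauge such that
\begin{equation}\label{form2}
\lim_{\delta\to0}\ \max_{Q\in\mathcal{D}_{\delta}}\frac{\mu(Q)}{h(\delta)}=0,
\end{equation}
and let $\epsilon\in(0,1)$. Then there are a compact set $B\subset\spt\mu$ with $\mathcal{H}^{h}(B)>0$, and an open set $G\subset\R^{d}\setminus B$ with $\lambda(G)\leq\epsilon$, such that
\[
\{x\in\R^{d}:x-SB\subset G\}
\]
is dense in $\R^{d}$ for every $S\in\Sim(d)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:general}]
Let $\lambda=\mu$ be Lebesgue measure on $[0,1]^{d}$. Then \eqref{form2} follows from the hypothesis on $h$. The set $A:=[0,1]^{d}\setminus G$ is compact, contains $B$, and satisfies $\mathcal{L}^{d}(A)\geq1-\epsilon$. If $x-SB\subset G$, then $x\notin A+SB$. So the compact set $A+SB$ has dense complement.
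\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Note that $\mu$ has no atoms, by \eqref{form2} and $h(0+)=0$. Fix a dense sequence $\{x_{n}\}_{n\geq1}\subset\R^{d}$, and put
\[
M_{n}:=\lceil10\cdot2^{n}/\epsilon\rceil\qquad\text{and}\qquad C_{n}:=\prod_{k=1}^{n}M_{k}^{M_{k}+1}.
\]
Using \eqref{form2}, choose dyadic numbers $\delta_{1}>\delta_{2}>\dots$ such that
\begin{equation}\label{form3}
C_{n}\mu(Q)\leq h(\delta),\qquad Q\in\mathcal{D}_{\delta},\ \delta\leq\delta_{n}.
\end{equation}

We define probability measures $\mu_{n}\leq C_{n}\mu$ inductively, starting with $\mu_{0}:=\mu$ and $C_{0}:=1$. Given $\mu_{n-1}$, let $\mathcal{Q}_{n}$ be the finite family of cubes in $\mathcal{D}_{\delta_{n}}$ with positive $\mu_{n-1}$ measure. Apply Proposition \ref{mainProp} to $\lambda$, $\mu_{n-1}$ and $\mathcal{Q}_{n}$, with $x_{0}=x_{n}$, $\rho=1/n$ and $M=M_{n}$. Call the resulting sets $F_{n}$ and $G_{n}$, and define
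\[
\mu_{n}:=\sum_{Q\in\mathcal{Q}_{n}}\frac{\mu_{n-1}(Q)}{\mu_{n-1}(F_{n}\cap Q)}\,\mu_{n-1}|_{F_{n}\cap Q}.
\]
Property (ii) gives $\mu_{n}\leq M_{n}^{M_{n}+1}\mu_{n-1}\leq C_{n}\mu$. Moreover,
\begin{equation}\label{form4}
\mu_{n}(Q)=\mu_{n-1}(Q),\qquad Q\in\mathcal{D}_{\delta},\ \delta\geq\delta_{n}.
\end{equation}
Finally, set
\[
B:=\spt\mu\cap\bigcap_{n\geq1}F_{n}\qquad\text{and}\qquad G:=\bigcup_{n\geq1}G_{n}.
\]

The set $B$ is compact, $G$ is open and disjoint from $B$, and $\lambda(G)\leq\sum_{n}10/M_{n}\leq\epsilon$. If $S$ has ratio $t$, then by (iii) there are points $x_{n}'$ with
\begin{equation}\label{form5}
|x_{n}'-x_{n}|<(1+t)/n\qquad\text{and}\qquad x_{n}'-SB\subset G_{n}.
\end{equation}
Every tail of $\{x_{n}\}$ is dense, so every tail of $\{x_{n}'\}$ is dense as well. This proves the last assertion of the theorem.

It remains to show that $\mathcal{H}^{h}(B)>0$. Let $\nu$ be a weak limit of a subsequence of $\{\mu_{n}\}$. Since $\mu_{k}$ is carried by the compact set $\spt\mu\cap F_{1}\cap\dots\cap F_{n}$ for all $k\geq n$, the measure $\nu$ is a probability measure on $B$. Let $Q\in\mathcal{D}_{\delta}$, where $\delta_{n+1}<\delta\leq\delta_{n}$. By \eqref{form4} and \eqref{form3},
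\[
\mu_{k}(Q)=\mu_{n}(Q)\leq C_{n}\mu(Q)\leq h(\delta),\qquad k\geq n.
\]
Now let $E\subset\R^{d}$ be a set with $r:=\diam E\in(0,\delta_{1}]$. Then $E$ is contained in an open ball $V$ of radius $2r$, which is covered by $O_{d}(1)$ dyadic cubes of side $\delta\in(r/2,r]$. Since $V$ is open, it follows that $\nu(V)\leq\limsup_{k}\mu_{k}(V)\lesssim_{d}h(r)$. The mass distribution principle gives $\mathcal{H}^{h}(B)>0$.
\end{proof}

\begin{remark}
Let $K\subset\R^{d}$ be any compact set with $\mathcal{H}^{s}(K)>0$, $s>0$. By Frostman's lemma, Theorem \ref{thm:general} applies to a measure on $K$ with $h(r)=r^{s}\log(1/r)$ for small $r$. So there are a compact subset $B\subset K$ with $\Hd B\geq s$, and a compact set $A$ of positive measure, such that all the sums $A+SB$ are nowhere dense. For instance, $B$ may be a full-dimensional subset of the middle-thirds Cantor set.
\end{remark}

\begin{remark}\label{rem:packing}
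Take $\lambda$ to be the standard Gaussian measure. Then $Z:=\bigcap_{k}\bigcup_{n\geq k}G_{n}$ is Lebesgue null, because $\sum_{n}\lambda(G_{n})<\infty$. For fixed $S$ and $k$, the set of those $x$ with $x-SB\subset\bigcup_{n\geq k}G_{n}$ is open since $B$ is compact, and dense by \eqref{form5}. Baire's theorem, applied with $-S$ in place of $S$, shows that $x+SB\subset Z$ for a residual set of $x$. Thus one null set contains a translate of every similar copy of $B$.
\end{remark}

\section{Proof of Theorem \ref{thm:regular}}\label{s4}

The losses in Proposition \ref{mainProp} grow with $M$, and its proof gives no control on the scale at which they occur. Both features are incompatible with Ahlfors regularity. We will instead use only two pairs of centres at a time, and place the centres far away, so that each shell set affects one generation of a Cantor construction.

\subsection{The Cantor construction}
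Fix $0<s<d$, and an integer $L$ so large that
\begin{equation}\label{form6}
L^{1/10}\geq40\sqrt d,\qquad L^{s}\geq2,\qquad\frac{L^{d}}{320\sqrt d}\geq L^{s}+1.
\end{equation}
Let $\mathcal{C}_{n}$ be the family of closed $L$-adic cubes of side $L^{-n}$ contained in $[0,1]^{d}$. The \emph{children} of $Q\in\mathcal{C}_{n-1}$ are the $L^{d}$ cubes of $\mathcal{C}_{n}$ contained in $Q$. Define integers $m_{n}:=\lceil L^{ns}/(m_{1}\cdots m_{n-1})\rceil$ for $n\geq1$. By induction, using $L^{s}\geq2$,
\begin{equation}\label{form7}
L^{ns}\leq m_{1}\cdots m_{n}\leq2L^{ns}\qquad\text{and}\qquad1\leq m_{n}\leq L^{s}+1.
\end{equation}

We will choose families $\mathcal{A}_{n}\subset\mathcal{C}_{n}$, starting with $\mathcal{A}_{0}=\{[0,1]^{d}\}$, so that $\mathcal{A}_{n}$ consists of exactly $m_{n}$ children of each cube in $\mathcal{A}_{n-1}$. Then we set $A:=\bigcap_{n}\bigcup\mathcal{A}_{n}$.

However the children are chosen, $A$ is Ahlfors $s$-regular. To see this, choose a random nested sequence $Q_{n}\in\mathcal{A}_{n}$ by picking one of the selected children uniformly at each step, and let $\mu$ be the law of the point $\bigcap_{n}Q_{n}$. By \eqref{form7}, each cube of $\mathcal{A}_{n}$ is visited with probability $\sim L^{-ns}$. A ball of radius $r\sim L^{-n}$ centred on $A$ meets boundedly many cubes of $\mathcal{A}_{n}$, and contains a selected cube of comparable size. So its $\mu$ measure is $\sim r^{s}$, with constants depending on $d$ and $L$.

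The next lemma says that all the children in one generation may be chosen inside a given shell set.

\begin{lemma}\label{lem:children}
Let $c\in\R^{d}$ with $|c|\geq2\sqrt d$, let $N>0$ and $\phi\in\R$, and let $n\geq1$ be an integer such that
\begin{equation}\label{form8}
L^{1/10}\leq L^{n}|c|/N\leq L^{9/10}.
\end{equation}
Then every $Q\in\mathcal{C}_{n-1}$ has at least $m_{n}$ children contained in $T(c,N,\phi,\tfrac1{10})$.
\end{lemma}

\begin{proof}
Write $\ell:=L^{-n}$, $w:=|c|/N$ and $u(y):=N\log|y-c|$. Pick an index $i$ with $|c_{i}|\geq|c|/\sqrt d$. For $y\in[0,1]^{d}$ we have $|c|/2\leq|y-c|\leq2|c|$ and $|y_{i}-c_{i}|\geq|c|/(2\sqrt d)$. Therefore
\begin{equation}\label{form9}
|\nabla u(y)|\leq\frac2w\qquad\text{and}\qquad|\partial_{i}u(y)|\geq\frac1{8\sqrt d\,w},\qquad y\in[0,1]^{d}.
\end{equation}

Consider a segment of length $L\ell$ crossing $Q$ parallel to the $i$th coordinate axis. By \eqref{form9}, the function $u$ maps it monotonically onto an interval $I$ of length
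\[
|I|\geq\frac{L\ell}{8\sqrt d\,w}\geq\frac{L^{1/10}}{8\sqrt d}\geq1.
\]
Hence $\{v\in I:\|v-\phi\|\leq\tfrac1{20}\}$ has length at least $\lfloor|I|\rfloor/10\geq|I|/20$. By \eqref{form9} again, the preimage of this set in the segment has length at least
\[
\frac w2\cdot\frac{|I|}{20}\geq\frac{L\ell}{320\sqrt d}.
\]
By Fubini's theorem, $T(c,N,\phi,\tfrac1{20})$ covers at least a fraction $1/(320\sqrt d)$ of $Q$. So it meets at least $L^{d}/(320\sqrt d)\geq m_{n}$ children of $Q$, by \eqref{form6} and \eqref{form7}.

The oscillation of $u$ on a child of $Q$ is at most $2\sqrt d\,\ell/w\leq2\sqrt d\,L^{-1/10}\leq\tfrac1{20}$. Thus each of these children is contained in $T(c,N,\phi,\tfrac1{10})$.
\end{proof}

\subsection{A countable list of tasks}
Let $V=U(x_{0},r)$ be a ball with rational centre and radius, and let $S_{0}\in\Sim(d)$. We choose points $b_{0},b_{1}\in\R^{d}$ and put $a_{j}:=x_{0}-S_{0}b_{j}$. Taking first $b_{0}$ and then $b_{1}$ sufficiently far from the origin, we can arrange that
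\begin{equation}\label{form10}
|a_{0}|,|b_{0}|\geq2\sqrt d,\qquad|a_{1}|\geq L|a_{0}|,\qquad|b_{1}|\geq L|b_{0}|.
\end{equation}
The set
\[
\{S\in\Sim(d):a_{0}+Sb_{0}\in V\text{ and }a_{1}+Sb_{1}\in V\}
\]
is an open neighbourhood of $S_{0}$. For each $V$, countably many of these neighbourhoods cover $\Sim(d)$. We obtain a countable family $\Gamma$ of quadruples $(a_{0},a_{1},b_{0},b_{1})$, all satisfying \eqref{form10}, with the following property:
\begin{itemize}
\item[($\ast$)] for every non-empty open set $V\subset\R^{d}$ and every $S\in\Sim(d)$, some quadruple in $\Gamma$ satisfies $a_{j}+Sb_{j}\in V$ for both $j=0$ and $j=1$.
\end{itemize}

A \emph{task} consists of a quadruple in $\Gamma$ and an ordered pair $(P,P')$ of distinct cubes in some $\mathcal{C}_{k}$, $k\geq1$. There are countably many tasks. We enumerate them, and carry them out one at a time.

\subsection{Carrying out a task}
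Assume that $\mathcal{A}_{0},\dots,\mathcal{A}_{n_{0}}$ have been chosen, and that the next task is given by $(a_{0},a_{1},b_{0},b_{1})\in\Gamma$ and $P,P'\in\mathcal{C}_{k}$.

For a centre $c\in\{a_{0},a_{1},b_{0},b_{1}\}$, condition \eqref{form8} holds with some integer $n=n(c)$ precisely when the fractional part of $\log_{L}(|c|/N)$ lies in $[\tfrac1{10},\tfrac9{10}]$. This excludes one fifth of the possible values of $\log_{L}N$ modulo $1$. There are only four centres, so there are arbitrarily large $N$ for which \eqref{form8} can be satisfied for all of them, with
\[
n(c)=-\lfloor\log_{L}(|c|/N)\rfloor.
\]
Fix such an $N$, so large that all four integers $n(c)$ exceed $\max\{n_{0},k\}$. By \eqref{form10},
\begin{equation}\label{form11}
n(a_{1})<n(a_{0})\qquad\text{and}\qquad n(b_{1})<n(b_{0}).
\end{equation}

Now choose the families $\mathcal{A}_{n}$ for $n_{0}<n\leq\max\{n(a_{0}),n(b_{0})\}$, subject to the following rules for $j\in\{0,1\}$.
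\begin{itemize}
\item The cubes of $\mathcal{A}_{n(a_{j})}$ contained in $P$ are chosen inside $T(a_{j},N,\tfrac12,\tfrac1{10})$.
\item The cubes of $\mathcal{A}_{n(b_{j})}$ contained in $P'$ are chosen inside $T(b_{j},N,\tfrac j2,\tfrac1{10})$.
\end{itemize}
All other choices are arbitrary. Because of \eqref{form11} and $P\neq P'$, the children of any given cube are subject to at most one rule. So Lemma \ref{lem:children} shows that the rules can be obeyed. Every task adds at least one generation, and the construction of $A$ is complete.

\subsection{The sums are nowhere dense}
For $P\in\mathcal{C}_{k}$, let
\[
A_{P}:=\bigcap_{n\geq k}\ \bigcup\{Q\in\mathcal{A}_{n}:Q\subset P\}.
\]
This set is compact, possibly empty, and $A=\bigcup_{P\in\mathcal{C}_{k}}A_{P}$ for every $k$. Fix $S\in\Sim(d)$, with ratio $t$.

\begin{claim}\label{c2}
If $P,P'\in\mathcal{C}_{k}$ are distinct, then $A_{P}+SA_{P'}$ is nowhere dense.
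\end{claim}

\begin{proof}
Let $V$ be a non-empty open set, and take the quadruple given by ($\ast$). Let $N$ be the number used in the task formed by this quadruple and $(P,P')$. Choose $j\in\{0,1\}$ with $\|N\log t+j/2\|\leq1/4$. We show that the point $a_{j}+Sb_{j}\in V$ does not belong to the compact set $A_{P}+SA_{P'}$.

Assume to the contrary that $y+Sz=a_{j}+Sb_{j}$ with $y\in A_{P}$ and $z\in A_{P'}$. By the second rule, $z\in T(b_{j},N,\tfrac j2,\tfrac1{10})$, so Lemma \ref{lem:shells} gives
\[
\big\|N\log|y-a_{j}|\big\|\leq\tfrac14+\tfrac1{10}=\tfrac7{20}.
\]
By the first rule, $y\in T(a_{j},N,\tfrac12,\tfrac1{10})$, so the same quantity is at least $\tfrac12-\tfrac1{10}=\tfrac8{20}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
If $y,z\in A$ are distinct and $k$ is large, then $y\in A_{P}$ and $z\in A_{P'}$ for two distinct cubes $P,P'\in\mathcal{C}_{k}$. Consequently
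\[
A+SA=(\mathrm{Id}+S)A\ \cup\ \bigcup_{k\geq1}\ \bigcup_{\substack{P,P'\in\mathcal{C}_{k}\\P\neq P'}}(A_{P}+SA_{P'}).
\]
The compact set $(\mathrm{Id}+S)A$ has Hausdorff dimension at most $s<d$, so it is nowhere dense. The other sets on the right are nowhere dense by Claim \ref{c2}. By Baire's theorem, $A+SA$ has empty interior, and being compact it is nowhere dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $A\subset[0,1]$ be the set given by Theorem \ref{thm:regular} with $d=1$ and dimension $(s-m+1)/2\in[\tfrac12,1)$. The product
\[
E:=A\times A\times[0,1]^{m-1}\times\{0\}^{n-m-1}\subset\R^{n}
\]
is Ahlfors $s$-regular. Let $W\subset\R^{n}$ be an $m$-dimensional subspace, and let $\pi_{W}$ be the orthogonal projection to $W$. There is a unit vector $v\in W$ satisfying the $m-1$ linear conditions $v_{i}=0$, $3\leq i\leq m+1$. Then
\[
\{v\cdot x:x\in\pi_{W}(E)\}=\{v\cdot x:x\in E\}=v_{1}A+v_{2}A.
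\]
This set has empty interior: by Theorem \ref{thm:regular} if $v_{1}v_{2}\neq0$, and because $\Hd A<1$ otherwise. Since $x\mapsto v\cdot x$ is an open map from $W$ to $\R$, the compact set $\pi_{W}(E)$ has empty interior in $W$.
\end{proof}

\end{document}
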